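# Finite-time singularities of the G₂-Laplacian flow on compact manifolds, with and without torsion blow-up

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A closed G₂-structure $\varphi$ has torsion $\tau(\varphi)=d^*\varphi$ and scalar curvature $-\frac12|\tau|^2$. Bryant's Laplacian flow [Br] is
$$\partial_t\varphi=\Delta_\varphi\varphi=d\tau(\varphi).$$
On a compact manifold it has a unique short-time solution [BX]. Lotay's survey [Lo] lists two basic open problems.

1. Does any compact Laplacian flow develop a singularity in finite time?
2. Does the flow exist as long as the torsion stays bounded? This is a question of Lotay and Wei [LW].

**Previous results.** Lotay and Wei [LW] proved that the flow extends while $d\tau$ is bounded. Fine and Yao [FY] answered question 2 affirmatively for the hypersymplectic reduction. Under bounded torsion, Chen [Ch] proved noncollapsing, and He and Yan [HY] proved pseudolocality in papers posted in October 2026 and motivated by question 2.

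To my knowledge, all known finite-time singularities are noncompact. They include homogeneous shrinkers [La] and the asymptotically conical shrinker of Haskins and Nordström on $\Lambda^2_-S^4$ [HN]. See [Kh] for a recent account.

We answer question 1 positively and question 2 negatively.

**Theorem A.** Let $\varphi_*$ be a closed G₂-structure on a compact 7-manifold $M$. Let $\Sigma\subset M$ be an embedded 4-sphere that is coassociative, meaning that $\varphi_*$ pulls back to zero on it. Fix a neighbourhood $U$ of $\Sigma$ and $m\in\{\frac12\}\cup\{2,3,4,\dots\}$. For every sufficiently small $T>0$ there is a smooth Laplacian flow $\varphi(t)$, $t\in[-T,0)$, with the following properties.

1. $\varphi(-T)$ equals $\varphi_*$ outside $U$, and is joined to $\varphi_*$ by a path of cohomologous closed G₂-structures.
2. As $t\to0$, $|t|^{2m}\max_M|\mathrm{Rm}|$ tends to a finite positive limit.
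3. If $m=\frac12$, then $|t|\max_M|\tau|^2\to1$, and the blow-up limit is the Haskins–Nordström shrinker.
4. If $m\ge2$, then **the torsion stays bounded**, even in $C^{0,a}(g(t))$ with $a=1-\frac3{2m}$. The blow-up limit is the torsion-free Bryant–Salamon structure on $\Lambda^2_-S^4$.

By [LW], a $C^1$ bound on $\tau$ prevents singularities. By part 4, no $C^{0,a}$ bound with $a<1$ does.

**Theorem B.** The hypothesis of Theorem A holds on a simply connected $M$, with $\varphi_*$ joined through cohomologous closed G₂-structures to a torsion-free structure with holonomy G₂.

So the stability of torsion-free structures [LW2] does not extend to their whole path component.

**Method.** Our ansatz resembles the dimensional reduction of Karigiannis, Picard and Suan [KPS], who lift geometric flows to G₂-flows through complex threefolds. Here we lift a scalar equation through the twistor space $\mathbb{CP}^3$. Its linearisation at the torsion-free cone is the radial heat equation on $\mathbb R^3$, and heat polynomials give the collapse rates. We implant the lift in $M$ and correct it to an exact solution, using no symmetry of $M$. Theorem B comes from gluing two products $S^1\times\mathrm{CY}_3$.

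Adjusting finitely many unstable modes is an idea used for other flows by Velázquez [Ve] and Stolarski [St].

Throughout, $\Delta=dd^*+d^*d$.

## 2. Lifting a scalar equation

Let $N=\Lambda^2_-S^4$, with zero section $\Sigma$ and fibre radius $h$. We use the standard invariant forms on the unit sphere bundle $\mathbb{CP}^3$ [BS, HN, HJN]. The form $\omega_1$ is the fibre area form, $\Theta=h\omega_2$ is the tautological 2-form of $N$, and
$$d\omega_1=\tfrac12\alpha,\qquad d\omega_2=\alpha,\qquad d\hat\alpha=-(\omega_1+\omega_2)^2 .$$
For positive functions $x(\ell),y(\ell)$ put $\omega=x^2\omega_1+y^2\omega_2$. Then $\varphi=d\ell\wedge\omega+xy^2\alpha$ is positive, with $*\varphi=\frac12\omega^2-xy^2d\ell\wedge\hat\alpha$. If $\varphi$ is closed, the identities $d{*\varphi}=\tau\wedge\varphi$ and $\tau\wedge*\varphi=0$ give
$$\tau=\tau_2\Big(\omega_2-\frac{2x^2}{y^2}\omega_1\Big),\qquad \tau_2=(y^2)_\ell-x. \tag{2.1}$$

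The form $\kappa=\omega_1-\frac12\omega_2$ is closed. Call $w(h)$ *admissible* if $w/h^3$ is a smooth positive function of $h^2$ and $q=w_h$ lies in $(0,2)$ for $h>0$. This is a convex condition. Define the lift
$$\varphi_w=d(\Theta+w\kappa).$$
It has the form above, with
$$\frac{x^2}{y^2}=\mu:=\frac{2q}{2-q},\qquad xy^2=h,\qquad dh=(\tfrac12x^2+y^2)\,d\ell .$$
It is smooth and positive across $\Sigma$, where it equals $d\Theta$ plus a fibre volume form. Comparing coefficients in (2.1) gives
$$\tau(\varphi_w)=\mathcal N(w)\kappa+Y_w\lrcorner\varphi_w,\qquad Y_w=\frac{2(1-\mu)\tau_2}{(2+\mu)y^2}\,\partial_\ell, \tag{2.2}$$
where
$$\mathcal N(w)=-3q\tau_2=q\,h^{1/3}\mu^{-2/3}\Big[\big(1+\tfrac\mu2\big)\frac{h\mu_h}{\mu}-2(1-\mu)\Big].\tag{2.3}$$
Both terms in (2.2) are smooth on $N$, since $y,\mu$ are even in $h$ and $\tau_2$ is odd. Thus solutions of $w_t=\mathcal N(w)$ lift to Laplacian flows modulo diffeomorphisms.

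Put $r=2h^{1/3}$, and let $\delta_\lambda$ be the fibre dilation $r\mapsto\lambda r$. We need three known solutions.

**The cone.** The function $w=\frac23h$ gives the torsion-free cone over $\mathbb{CP}^3$, with radius $r$. By (2.3), the linearisation of $\mathcal N$ there is
$$\mathsf L=\tfrac94h^{4/3}\partial_h^2+3h^{1/3}\partial_h=\partial_r^2+\tfrac2r\partial_r .$$

**Bryant–Salamon.** The relation $\mu^2(1-\mu)^{-3}=h^4\varepsilon^{-12}$ defines an admissible $W_\varepsilon$ with $\mathcal N(W_\varepsilon)=0$. Here $q$ is analytic in $\varepsilon^4/r^4$, so integration gives
$$W_\varepsilon=\tfrac23h+c_3\varepsilon^3+c_4\varepsilon^4r^{-1}+\varepsilon^8r^{-5}J(\varepsilon^4/r^4),\tag{2.4}$$
with constants $c_3,c_4$ and $J$ smooth on $[0,\infty)$.

**The shrinker** [HN]. For $t<0$ take $x=\ell$ and $y^2=\frac32|t|+\frac14\ell^2$. Equivalently,
$$w=\tfrac13\ell^3,\qquad h=\tfrac32|t|\ell+\tfrac14\ell^3. \tag{2.5}$$
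Then $\tau_2=-\ell/2$ and $w_t=\frac32\ell q=\mathcal N(w)$. Also $|\tau|^2=\frac32\ell^2y^{-4}$, whose maximum is $1/|t|$.

## 3. An approximate solution on M

**Lemma 1.** There is a tubular neighbourhood $N\supset\{h<h_0\}\hookrightarrow U$ such that $\varphi_*$ can be deformed within $U$, through cohomologous closed G₂-structures, to equal $\varphi_{h^3}$ near $\Sigma$.

*Proof.* This is a local flexibility argument in the sense of Gromov; compare [BH].

First we deform the values along $\Sigma$. Let $e_i$ be a local frame of the normal bundle $\nu$. Along $\Sigma$,
$$\varphi_*=\mathrm{vol}_\nu+\sum e^i\wedge j(e_i),$$
where $j:\nu\to\Lambda^2_-(g_0)$ is an isomorphism, for the induced metric $g_0$ and a suitable orientation. Join $g_0$ to the round metric by a path $g_s$. Let $j_s$ be $j$ followed by the projection onto $\Lambda^2_-(g_s)$. It is an isomorphism, because the wedge product is definite of opposite signs on $\Lambda^2_-(g_0)$ and $\Lambda^2_+(g_s)$.

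The forms $\mathrm{vol}_\nu+\sum e^i\wedge j_s(e_i)$ are nondegenerate, hence positive by continuity. Identify $\nu$ with $N$ by $j_1$, take the corresponding tubular neighbourhood, and then interpolate the fibre volume forms. We obtain a path $\xi_s$ of positive forms along $\Sigma$ from $\varphi_*$ to $\varphi_{h^3}$.

Each $\xi_s$ has a closed extension near $\Sigma$. Extend its parts $\xi',\xi''$ of normal degrees 1 and 3 arbitrarily, and take $d\big(h\partial_h\lrcorner(\xi'+\frac13\xi'')\big)$.

After subdividing the path, it suffices to pass from a closed G₂-structure $\varphi$ to a closed germ $\varphi'$, when both pull back to zero on $\Sigma$ and the segment between them is positive along $\Sigma$. The radial homotopy formula gives $\varphi'-\varphi=d\gamma$ with $|\gamma|\le Ch$. Take a logarithmic cutoff $\chi$, equal to 1 near $\Sigma$, with small support and $h|d\chi|$ small. Then
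$$\varphi+s\,d(\chi\gamma)=(1-s\chi)\varphi+s\chi\varphi'+s\,d\chi\wedge\gamma$$
is positive for $0\le s\le1$. ∎

Extend $r$ to a positive smooth function on $M\setminus\Sigma$. Set
$$\varepsilon=|t|^m,\qquad R=(r^6+|t|^3)^{1/6},\qquad \rho=(r^6+\varepsilon^6)^{1/6},\qquad \varpi_j=R^j\rho^{-5/2}.$$
On $M\times[-1,0)$ we have $cR^{2m}\le\rho\le R$. Define the model $\bar\varphi$ and two constants as follows.

- If $m=\frac12$, then $\bar\varphi(t)$ is the shrinker, $a=0$ and $\Gamma_0=\frac92$.
- If $m\ge2$, then $\bar\varphi(t)=\varphi_{W_\varepsilon}$, $a=1-\frac3{2m}$ and $\Gamma_0=11m-3$.

In both cases $\varepsilon^{-3}\delta_\varepsilon^*\bar\varphi(t)=\bar\varphi(-1)$, and on $M$
$$\rho^{-2}\varpi_\Gamma\le C\rho^a\qquad\text{for }\Gamma\ge\Gamma_0.\tag{3.1}$$

On each cylinder $B(x,c\rho)\times[t-c^2\rho^2,t]$, the functions $R$ and $\rho$ are comparable to constants. By scaling and (2.4), $\bar\varphi$ is uniformly smooth there after rescaling by $\rho$. We write $u=O(b)$ to mean $\rho^{i+2j}|\nabla^i\partial_t^ju|\le C_{ij}b$ for all $i,j$.

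**Proposition 2.** For some $T_0>0$ there are closed G₂-structures $\hat\varphi(t)$, vector fields $Y$ and 2-forms $E$ on $M\times[-T_0,0)$, smooth up to $t=0$ away from $\Sigma$, such that
$$\partial_t\hat\varphi=d\big(\tau(\hat\varphi)-Y\lrcorner\hat\varphi+E\big),\qquad E=O(\rho^{-2}\varpi_{\Gamma_0+1}).\tag{3.2}$$
Each $\hat\varphi(t)$ has property 1 of Theorem A. Near $\Sigma$:

- if $m=\frac12$, then $\hat\varphi=\bar\varphi$ and $Y=Y_w$, with $w$ as in (2.5);
- if $m\ge2$, then $\hat\varphi-\bar\varphi=O(\rho^{1+a})$ and $Y=O(\rho^a)$.

*Proof.* We first define $w$ for small $r$ and $|t|$. If $m=\frac12$, use (2.5). If $m\ge2$, then $\varepsilon=(-t)^m$ is a polynomial, so
$$p=c_3\sum_{j\ge1}\frac{r^{2j}}{(2j+1)!}\partial_t^j(\varepsilon^3)+c_4\sum_{j\ge1}\frac{r^{2j-1}}{(2j)!}\partial_t^j(\varepsilon^4)$$
is a finite sum. It satisfies
$$\partial_t\big(c_3\varepsilon^3+c_4\varepsilon^4r^{-1}+p\big)=\mathsf Lp.\tag{3.3}$$
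Put $w=W_\varepsilon+\chi(r/\varepsilon)p$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$.

For $r\ge\varepsilon$ we have $p=O(R^{6m-2}\rho^2)$ and $\kappa=O(\rho^{-2})$. Hence $w$ is admissible for small $R$, and
$$\varphi_w-\bar\varphi=O(R^{6m-2}\rho^{-1})=O(\rho^{1+a}).$$
It follows that $\tau(\varphi_w)$, $Y_w$ and $\mathcal N(w)\kappa$ are $O(R^{6m-2}\rho^{-2})$, which is $O(\rho^a)$. We claim that
$$(w_t-\mathcal N(w))\kappa=O(R^{11m-2}\rho^{-9/2}).\tag{3.4}$$

For $r\le2\varepsilon$, both terms are $O(R^{2m-2})$. This suffices because $\rho\sim R^{2m}$ there.

For $r\ge2\varepsilon$, note that $\mathcal N(w)/r$ is a smooth function of $(q,hq_h)$, and that $\partial_hW_\varepsilon-\frac23=O(R^{8m}\rho^{-4})$. Taylor expansion about $W_\varepsilon$ gives
$$\mathcal N(w)=\mathsf Lp+O(R^{14m-2}\rho^{-4}+R^{12m-4}\rho^{-1}).$$
By (2.4) and (3.3), $w_t=\mathsf Lp+O(R^{16m-2}\rho^{-5})$. Since $R^{2m}\le C\rho$ and $m\ge2$, all three errors are $O(R^{11m-2}\rho^{-5/2})$. This proves (3.4).

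Now apply Lemma 1, and shrink $h_0$ so that the structure is $\varphi_{h^3}$ on $\{h<h_0\}$. Choose $w_c(h)$, smooth for $h>0$ with slope in $(0,2)$, equal to $w(h,0)$ on a small interval $[0,h_1]$ and to $h^3$ near $h_0$. Let $\chi_1(h)$ be supported in $[0,h_1)$ and equal to 1 near 0. For small $|t|$, the function
$$\hat w=w_c+\chi_1\big(w(\cdot,t)-w(\cdot,0)\big)$$
is admissible. Put $\hat\varphi=\varphi_{\hat w}$ in the tube, leaving the structure unchanged outside it. Put $Y=\chi_1Y_{\hat w}$ and $E=\hat w_t\kappa-\tau(\hat\varphi)+Y\lrcorner\hat\varphi$.

Near $\Sigma$, (2.2) gives $E=(w_t-\mathcal N(w))\kappa$, and elsewhere $E$ is smooth up to $t=0$. This gives (3.2). Property 1 follows from the convexity of admissibility. ∎

## 4. The equation for the correction

We recall the gauge fixing of Bryant and Xu [BX], with background $\hat\varphi$. Write a 3-form as $\eta=3f\hat\varphi+*(\xi\wedge\hat\varphi)+\eta_{27}$. By [Br, §6], the variation of the dual 4-form is
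$$*\big({-\eta}+7f\hat\varphi+2{*}(\xi\wedge\hat\varphi)\big).$$
Moreover,
$$d^*(f\hat\varphi)=f\tau-\nabla f\lrcorner\hat\varphi,\qquad d^*{*}(\xi\wedge\hat\varphi)=-{*}(d\xi\wedge\hat\varphi)=d\xi-3\pi_7d\xi .$$
Define $V(\eta)$ by $V\lrcorner\hat\varphi=7\nabla f\lrcorner\hat\varphi+6\pi_7d\xi$. Then the linearisation $\tau'$ of $\tau$ satisfies
$$\tau'(\eta)+V(\eta)\lrcorner\hat\varphi=-d^*\eta+2d\xi+F(\eta),\tag{4.1}$$
where $F(\eta)$ is algebraic and bilinear in $\tau(\hat\varphi)$ and $\eta$. For 2-forms $\sigma$ and 3-forms $\eta$ set
$$P\sigma=\partial_t\sigma+\Delta\sigma-F(d\sigma)+Y\lrcorner d\sigma,$$
$$Q(\eta)=\tau(\hat\varphi+\eta)-\tau(\hat\varphi)-\tau'(\eta)+V(\eta)\lrcorner\eta .$$
Suppose that
$$P\sigma=Q(d\sigma)-E.\tag{4.2}$$
Apply $d$ and use (3.2) and (4.1). We find that $\varphi=\hat\varphi+d\sigma$ satisfies
$$\partial_t\varphi=d\tau(\varphi)+\mathcal L_{V-Y}\varphi,\tag{4.3}$$
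which is the Laplacian flow modulo diffeomorphisms. Schematically,
$$Q(\eta)=Q_1(\eta)*\nabla\eta+Q_2(\eta)*\nabla\hat\varphi,\tag{4.4}$$
where $Q_i$ is smooth and vanishes to order $i$ at $0$.

**Norms.** Let $[u]_0$ be the scale-invariant parabolic $C^{1/2,1/4}$ norm on the cylinder at $(x,t)$, intersected with $\{t\ge-T\}$. For a number $\Gamma\in(\Gamma_0,\Gamma_0+1)$ to be fixed in §6, put
$$\|f\|_{\mathcal Y}=\sup\frac{\rho^2[f]_0}{\varpi_\Gamma},\qquad
\|\sigma\|_{\mathcal X}=\sup\frac{[\sigma]_0+\rho[\nabla\sigma]_0+\rho^2[\nabla^2\sigma]_0+\rho^2[\partial_t\sigma]_0}{\varpi_\Gamma}.$$
We use the same notation on the model spaces. Two standard facts hold uniformly in $T$.

First, local Schauder estimates bound $\|\sigma\|_{\mathcal X}$ in terms of $\|P\sigma\|_{\mathcal Y}$, $\sup|\sigma|/\varpi_\Gamma$, and the weighted $C^{2,1/2}$ norm of $\sigma(-T)$.

Second, suppose $T\le c^2\rho^2$ and $\sigma(-T)$ vanishes on $B(x,2c\rho)$. Then
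$$[\sigma]_0+\rho[\nabla\sigma]_0\le C(T/\rho^2)^{1/4}\,\varpi_\Gamma\|\sigma\|_{\mathcal X}.\tag{4.5}$$
Indeed, $\sigma$ is Lipschitz in time, and $\nabla\sigma$ is $\frac12$-Hölder in time by interpolation.

## 5. The heat equation on 2-forms

In this section $X$ is either the torsion-free cone, with $\rho=r$, or the Bryant–Salamon space with $\varepsilon=1$. We write $D=d+d^*$, and $\|\cdot\|$ is the $L^2$ norm.

**Lemma 3.** Every compactly supported 2-form $u$ on $X$ satisfies $\|u/\rho\|\le C\|Du\|$.

*Proof.* We use the Donnelly–Xavier identity [DX]. For a gradient field $Z$, integrating $\langle\mathcal L_Zu,u\rangle$ gives
$$\int\tfrac12(\operatorname{div}Z)|u|^2-\langle\nabla Z\cdot u,u\rangle=-\int\langle Z\lrcorner du,u\rangle+\langle Z\lrcorner u,d^*u\rangle,$$
where $\nabla Z$ acts as a derivation. Take $Z=b(r)\nabla r$ with $b>0$ and $|rb'|\le b$. On the cone, $\nabla Z$ has the eigenvalue $b'$ once and $b/r$ six times. The left integrand is therefore at least
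$$\Big(\frac{b'}2+\frac{3b}r-\frac{2b}r\Big)|u|^2\ge\frac b{2r}|u|^2 .$$
By Cauchy–Schwarz,
$$\int \frac br|u|^2\le C\int br\,|Du|^2,\tag{5.1}$$
with $C$ independent of $b$. Taking $b=1/r$ settles the cone.

The Bryant–Salamon metric differs from the cone metric by $O(r^{-4})$. So (5.1) holds there for forms supported outside a fixed compact set. Hence $\|u/\rho\|\le C(\|Du\|+\|u\|_{L^2(K)})$ for some compact $K$. If the lemma failed, Rellich's theorem would give $u\ne0$ with $Du=0$ and $u/\rho\in L^2$.

Apply (5.1) with $b=\min(r,L^2/r)$ to this $u$, cut off near the core. The error from a cutoff at infinity tends to zero because $u/\rho\in L^2$. The right side is bounded independently of $L$, so $u\in L^2$.

On an asymptotically conical $n$-manifold, the space of $L^2$ harmonic $k$-forms is isomorphic to $H^k_c$ for $k<n/2$ [HHM, Theorem 1A]. But $H^2_c(N)\cong H^5(N)^*=0$, a contradiction. ∎

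Let $K_s(x,y)$ be the heat kernel of the Friedrichs extension of $\Delta$ on 2-forms. Put $A_x=1+\sqrt s/\rho(x)$.

**Lemma 4.** There is $\beta\in(0,\frac52)$ such that, for all $s>0$,
$$|K_s(x,y)|\le Cs^{-7/2}(A_xA_y)^\beta e^{-d(x,y)^2/Cs}.$$

*Proof.* For bounded Lipschitz $\psi$ and $u$ in the domain of $\Delta$,
$$\|D(\psi u)\|^2=\langle\psi^2u,\Delta u\rangle+\big\||d\psi|\,u\big\|^2.\tag{5.2}$$
Let $u=e^{-s\Delta}z$ with $\|z\|=1$, so that $\|\Delta u\|\le1/s$. Take $\psi=\max\{1,(\sqrt s/\rho)^\nu\}$, truncated at a large height, with $0<\nu<1$. Then $|d\psi|\le C\nu\psi/\rho$ and $\psi^2\le1+\sqrt s\,\psi/\rho$.

For small $\nu$, Lemma 3 absorbs the last term of (5.2). This gives
$$\|\psi u/\rho\|^2\le Cs^{-1}\big(1+\sqrt s\,\|\psi u/\rho\|\big),$$
so $\|\psi u/\rho\|\le Cs^{-1/2}$, independently of the truncation. Thus $u$ has $L^2$ norm at most $CA_x^{-1-\nu}$ on $B(x,c\rho)$.

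The local parabolic estimate at scale $c\sqrt s/A_x$ now gives $|u(x)|\le Cs^{-7/4}A_x^{5/2-\nu}$. By the semigroup property,
$$|K_s(x,y)|\le Cs^{-7/2}(A_xA_y)^{5/2-\nu}.$$

With exponential weights, (5.2) also gives the usual Davies–Gaffney estimate $\|1_Be^{-s\Delta}1_{B'}\|\le e^{-d(B,B')^2/4s}$. The same local estimate, applied in both variables, turns this into
$$|K_s(x,y)|\le Cs^{-7/2}(A_xA_y)^{7/2}e^{-d(x,y)^2/Cs}.$$
Take the geometric mean of the two bounds with weights $1-\frac\nu2$ and $\frac\nu2$. The resulting exponent is $\beta=\frac52-\frac12\nu(1-\nu)$. ∎

Balls in $X$ have at most Euclidean volume, and $\int_{\rho\le L}\rho^{-b}\le CL^{7-b}$ for $0\le b<7$. So the Gaussian average of $\rho^{-b}$ around $x$ is at most $C(\rho(x)+\sqrt s)^{-b}$. Since $\frac92+\beta<7$, we obtain, for $b\in\{\frac52,\frac92\}$ and $n\ge0$,
$$\int|K_s(x,y)|\Big(1+\frac{d(x,y)}{\sqrt s}\Big)^n\rho(y)^{-b}\,dy\le C_n\,\rho(x)^{-\beta}\big(\rho(x)+\sqrt s\big)^{\beta-b}.\tag{5.3}$$
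For $b=\frac92$, the integral of the right side over $s\in(0,\infty)$ is $C\rho(x)^{-5/2}$, because $\beta<\frac52$. Duhamel's formula gives the following.

**Corollary 5.** If $|f|\le\rho^{-9/2}$ on $X\times[0,\infty)$, then the Duhamel solution of $(\partial_s+\Delta)u=f$, $u(0)=0$, satisfies $|u|\le C\rho^{-5/2}$ for all time.

## 6. Solving up to the singular time on a self-similar model

Define a model $(X,P_0)$ as follows.

- If $m=\frac12$, then $X=N$ and $P_0$ is the operator $P$ of the shrinker. Here $\rho=R$.
- If $m\ge2$, then $X$ is the cone and $P_0=\partial_t+\Delta$. Here $\rho=r$.

In both cases $P_0$ is covariant under parabolic dilations.

**Proposition 6.** There are $\Gamma\in(\Gamma_0,\Gamma_0+1)$ and $L_0$ such that, on $X\times[-T,0)$, the operator $P_0$ has a linear right inverse $\mathcal Y\to\mathcal X$ with norm independent of $T$. The solutions it produces have smooth initial values, compactly supported in $\{r\le L_0\sqrt T\}$.

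*Proof.* By scaling we may take $T=1$. Put $k=\Gamma_0+2$. The Bochner formula and Cauchy–Schwarz show that $P_0\sigma=f$ implies
$$\mathscr L|\sigma|^2\le\rho^2|f|^2,\qquad \mathscr L=\partial_t+\Delta-C_0\rho^{-2}.\tag{6.1}$$

*Step 1: the Cauchy problem.* On $[-1,-\frac14]$, the problem $P_0\sigma=f$, $\sigma(-1)=z$ has a linear solution operator with two properties.

**(a)** If $j\ge\frac52$, $|z|\le\varpi_j$ and $|f|\le\rho^{-2}\varpi_j$, then $|\sigma|\le C_j\varpi_j$.

**(b)** If $f=0$, $|z|\le\varpi_k$ and $z$ vanishes for $r\ge L$, then $|\sigma(-\frac14)|\le C_L(1+\rho^{-\beta})$.

On the cone, use the heat kernel. Both properties follow from (5.3), since $R(y,t')\le C R(x,t)(1+d(x,y))$ on this time interval.

The shrinker has bounded geometry on this interval. Approximate by compactly supported data and use (6.1) with the barrier $e^{C(t+1)}\varpi_j^2$. This gives (a), and (b) is the case $j=\frac52$.

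*Step 2: an outer barrier.* There is a constant $\Lambda$ with the following property for $\frac52\le j\le k$.

**(c)** Let $P_0\sigma=f$ on $[-1,t_1]$, where $t_1<0$, $\sigma$ has polynomial growth, and $|f|\le\rho^{-2}\varpi_j$. If $|\sigma|\le\varpi_j$ at $t=-1$ and on $\{R^2\le\Lambda|t|\}$, then $|\sigma|\le2\varpi_j$ everywhere.

To see this, put $H=\varpi_j^2(1+BtR^{-2})$. On $\{R^2\ge2|t|\}$, homogeneity gives
$$\mathscr LH\ge R^{-2}\varpi_j^2\big(B-C-CB|t|R^{-2}\big).$$
Take $B=2C+4$ and $\Lambda=2BC$, where we may assume $C\ge1$. On $\{R^2\ge\Lambda|t|\}$ we then have $\frac12\varpi_j^2\le H\le\varpi_j^2$ and $\mathscr LH\ge\rho^{-2}\varpi_j^2$. The maximum principle gives $|\sigma|^2\le2H$. To control infinity, add a small multiple of $e^{C't}R^n$ to the barrier, with $n$ and $C'$ large.

*Step 3: there are finitely many unstable modes.* Let $\mathcal B$ be the Banach space of continuous 2-forms with $\sup|z|/\varpi_k(\cdot,-1)<\infty$ and $|z|/\varpi_k\to0$ as $r\to\infty$. Define
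$$(\mathcal D\sigma)(t)=2^{-1/2}\delta_{1/2}^*\sigma(t/4).$$
The bound $|\sigma|\le\varpi_j$ is equivalent to $|\mathcal D\sigma|\le2^{-j}\varpi_j$. Set $Sz=(\mathcal D\sigma)(-1)$, where $\sigma$ is the homogeneous solution with initial value $z$.

Let $\chi_L$ be a cutoff of bounded support, equal to 1 on $\{r\le L\}$. The bound in (b) is $o(\varpi_k)$ at infinity and at the vertex. By interior estimates and Arzelà–Ascoli, $S\chi_L$ is compact, with image in the closure of $C_c^\infty(X)$. Forms of bounded support are dense in $\mathcal B$, so by (a), $S$ maps all of $\mathcal B$ into this closure.

Next suppose $|z|\le\varpi_k$ and $z$ vanishes for $r\le L$. Then (a), with $j=k+1$, gives $|\sigma|\le CR\varpi_k/L$. For large $L$ this is at most $\varpi_k$ on $\{R^2\le\Lambda|t|\}$. By (c), $\|S(1-\chi_L)\|\le2^{1-k}$.

So the essential spectral radius of $S$ is at most $2^{-\Gamma_0-1}$. Choose $\Gamma\in(\Gamma_0,\Gamma_0+1)$ such that $\mathcal A=2^\Gamma S$ has no spectrum on the unit circle. The spectral projection $\Pi$ of $\mathcal A$ for $\{|\lambda|>1\}$ has finite rank, and its range lies in $S\mathcal B$. Approximating a basis of this range gives a finite-dimensional space $\mathcal W\subset C_c^\infty(X)$ that $\Pi$ maps isomorphically onto $\Pi\mathcal B$.

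*Step 4: choosing the initial value.* Let $\|f\|_{\mathcal Y}\le1$. Solve $P_0\sigma=f$ forward from $z_0\in\mathcal W$, applying Step 1 on successive rescaled intervals. The forms $\sigma_n=(2^\Gamma\mathcal D)^n\sigma$ satisfy $|P_0\sigma_n|\le\rho^{-2}\varpi_\Gamma$. Since $\Gamma<k$, (a) shows that $z_n=\sigma_n(-1)$ obeys
$$z_{n+1}=\mathcal Az_n+e_n,\qquad\|e_n\|_{\mathcal B}\le C,$$
where $e_n$ depends only on $f$, and linearly. Choose $z_0\in\mathcal W$ by
$$\Pi z_0=-\sum_{n\ge0}(\mathcal A|_{\Pi\mathcal B})^{-n-1}\Pi e_n .$$
Geometric series then bound both $\Pi z_n$ and $(1-\Pi)z_n$, uniformly in $n$.

By (a), $|\sigma_n|\le C\varpi_k$ on $[-1,-\frac14]$. On the part of this slab where $R^2\le\Lambda|t|$, we have $\varpi_k\le C\varpi_\Gamma$. Scaling back, $|\sigma|\le C\varpi_\Gamma$ on $\{R^2\le\Lambda|t|\}$ for all $t<0$. By (c) this bound holds everywhere. Schauder estimates finish the proof. ∎

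## 7. Proof of Theorem A

**Proposition 7.** For small $T$, the operator $P$ on $M\times[-T,0)$ has a linear right inverse $G:\mathcal Y\to\mathcal X$, bounded uniformly in $T$. Each $(Gf)(-T)$ is smooth and supported in $\{r\le L_0\sqrt T\}$.

*Proof.* First let $m\ge2$. Fix a small $r_1$. Choose a partition of unity $\zeta_0,\zeta_1,\zeta_2$, and cutoffs $\tilde\zeta_i$ equal to 1 on $\operatorname{supp}\zeta_i$, supported as follows.

| $i$ | $\zeta_i$ | $\tilde\zeta_i$ |
|---|---|---|
| 0 | $r\le\lvert t\rvert$ | $r\le\lvert t\rvert^{3/4}$ |
| 1 | $\lvert t\rvert^{5/4}\le r\le3r_1$ | $\lvert t\rvert^{3/2}\le r\le4r_1$ |
| 2 | $r\ge2r_1$ | $r\ge r_1$ |

Make the time-dependent transitions functions of $\log r/\log|t|$. Their scale-invariant derivatives are then at most $C/|\log T|$. Given $f\in\mathcal Y$, we solve a model equation with right side $\zeta_if$ in each region.

*The tip.* Substitute
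$$s=\int_{-T}^t\varepsilon^{-2}\,dt,\qquad \sigma_0=|t|^{\Gamma/2}\varepsilon^{-1/2}\,\delta_{1/\varepsilon}^*u(s).$$
On $\operatorname{supp}\tilde\zeta_0$ we have $R^2\sim|t|$, so the weight $\varpi_\Gamma$ becomes $\rho^{-5/2}$ on the unit Bryant–Salamon space. The operator $\varepsilon^2P$ becomes $\partial_s+\Delta$, up to two kinds of error:

- differentiating the prefactor and the dilation gives terms of scale-invariant size $C\rho^2/|t|\le CT^{1/2}$;
- the terms from $\hat\varphi-\bar\varphi$, $F$ and $Y$ have size $C\rho\le CT^{1/2}$.

Corollary 5 and Schauder estimates give $\sigma_0$, with zero initial value.

*The conical region.* Let $\sigma_1$ be given by Proposition 6. Its bound is independent of $r_1$. On $\operatorname{supp}\tilde\zeta_1$ we have $\rho\sim r$. By (2.4) and Proposition 2, the coefficients of $P-P_0$ there have scale-invariant size at most
$$C(R^{8m}\rho^{-4}+\rho)\le C(r_1+T^{1/2}).$$

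*The exterior.* Extend $P$ from $\{r\ge r_1\}$ to a smooth parabolic operator on $M\times[-T_0,0]$. Let $\sigma_2$ be the solution vanishing at $t=-T$.

Put $G'f=\sum\tilde\zeta_i\sigma_i$. The commutators $[P,\tilde\zeta_i]$ have first order. At the time-dependent transitions they contribute $C/|\log T|$. At the transitions in $\{r_1\le r\le4r_1\}$ the initial values vanish, so (4.5) applies. Altogether,
$$\|PG'-1\|\le C\big(r_1+|\log T|^{-1}\big)+C(r_1)T^{1/4}.$$
Choose $r_1$, and then $T$, so that this is at most $\frac12$. Put $G=G'(PG')^{-1}$.

If $m=\frac12$, omit row 0 and the lower bounds in row 1. Then $P=P_0$ on $\operatorname{supp}\tilde\zeta_1$, and only the last error term occurs. ∎

**Solving (4.2).** For $\sigma$ in the range of $G$, we claim that
$$[d\sigma]_0\le CT^{1/4}\|\sigma\|_{\mathcal X}\quad\text{everywhere}.\tag{7.1}$$
By (3.1), $\rho^{-1}\varpi_\Gamma\le C\rho$. This proves (7.1) where $\rho\le C'\sqrt T$. If $C'$ is large, then (4.5) applies at all other points and gives the factor $\rho(T/\rho^2)^{1/4}\le CT^{1/4}$.

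By (4.4) and (7.1), for $\sigma,\sigma'$ in a fixed ball in the range of $G$ and for small $T$,
$$\|Q(d\sigma)-Q(d\sigma')\|_{\mathcal Y}\le CT^{1/4}\|\sigma-\sigma'\|_{\mathcal X}.$$
By (3.2), $\|E\|_{\mathcal Y}\le C_E$ uniformly in $T$. So for small $T$, the map $f\mapsto Q(dGf)-E$ is a contraction of the ball of radius $C_E+1$ in $\mathcal Y$. Its fixed point gives a solution $\sigma=Gf$ of (4.2).

By (7.1), the forms $\hat\varphi+s\,d\sigma$ are positive for $0\le s\le1$. Together with the support of $\sigma(-T)$, this proves property 1 for $\varphi=\hat\varphi+d\sigma$.

**Regularity.** Equation (4.2) is a quasilinear strongly parabolic system, with leading coefficients close to those of $\Delta$. Its initial value is smooth, so Schauder bootstrapping shows that $\sigma$ is smooth on $M\times[-T,0)$. The same argument on the rescaled cylinders gives $\sigma=O(\varpi_\Gamma)$ for $t\ge-T/2$. By (3.1) and Proposition 2,
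$$\varphi-\bar\varphi=O(\rho^{1+a})\quad\text{near }\Sigma.\tag{7.2}$$
Away from $\Sigma$, all derivatives of $\varphi$ stay bounded. By (4.3), pulling back by the flow of $Y-V$ starting at time $-T$ gives a Laplacian flow. Properties 2–4 are invariant under diffeomorphisms, so we may check them on $\varphi$.

**Asymptotics.** By (7.2), $\varepsilon^{-3}\delta_\varepsilon^*\varphi(t)\to\bar\varphi(-1)$ smoothly on compact subsets of $N$. This identifies the blow-up limits. Also
$$|\mathrm{Rm}_\varphi-\mathrm{Rm}_{\bar\varphi}|\le C/\rho\le C/\varepsilon .$$
The model is not flat and its curvature decays at infinity, so property 2 follows.

Finally, (7.2) gives $\tau(\varphi)-\tau(\bar\varphi)=O(\rho^a)$. For $m=\frac12$, property 3 follows from the computation after (2.5). For $m\ge2$ we have $\tau(\bar\varphi)=0$, so
$$|\tau|\le C\rho^a,\qquad|\nabla\tau|\le C\rho^{a-1}.$$
The function $\rho$ is uniformly Lipschitz. Use the second bound for points at distance less than $c\rho$, and the first for all other pairs. This gives the uniform $C^{0,a}$ bound in property 4. ∎

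## 8. Proof of Theorem B

We find $\Sigma$ in the fixed set of an anti-G₂ involution of a glued manifold, in the spirit of Kovalev and Nordström [KN]. We use two known results.

**(i)** ([HHN, Theorems D and E]; [CHNP, §3].) Let $Z\to\mathbb P^1$ be a compact Kähler threefold with a smooth anticanonical K3 fibre $S$. Give $S$ a compatible hyperkähler structure whose Kähler class is the restriction of a Kähler class $\mathfrak k$ on $Z$. Then $Z\setminus S$ has a Calabi–Yau structure in the class $\mathfrak k$, exponentially asymptotic to $\mathbb R_+\times S^1\times S$. The metric is determined by its class, volume form and asymptotic limit.

**(ii)** ([Ko, Theorem 5.34]; [CHNP, Theorem 3.12].) Let $V_\pm$ be two such threefolds whose K3 surfaces are related by a hyperkähler rotation. Cut off the product G₂-structures on $S^1\times V_\pm$, and glue them along a long neck, exchanging the two circles. The resulting closed G₂-structure $\varphi_*$ has a cohomologous torsion-free perturbation, which is arbitrarily $C^0$-small when the neck is long enough.

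**The K3 surface.** Let $f=x_1^4+x_2^4+x_3^4-x_0^4$ and $S=\{f=0\}\subset\mathbb P^3$. Complex conjugation $c$ fixes a 2-sphere $C\subset S$. Let $\omega^I$ be the Ricci-flat Kähler form in the hyperplane class. Choose the phase of the holomorphic form $\omega^J+i\omega^K$ so that
$$c^*(\omega^I,\omega^J,\omega^K)=(-\omega^I,\omega^J,-\omega^K).$$
On the rotated surface $S_+=(S,J)$, the map $c$ is a holomorphic non-symplectic involution with fixed curve $C$.

**The first half.** Let $g$ be a generic real quartic that is positive on $\mathbb R^4\setminus0$. Let $Z_-$ be the blow-up of $\mathbb P^3$ along $\{f=g=0\}$, fibred by $f/g$, and put $V_-=Z_-\setminus S$. Conjugation lifts to $Z_-$ and acts as $-1$ on $H^2$. By the uniqueness in (i), it reverses the Kähler form of $V_-$. One component of its fixed set is the open 3-ball $\{f<0\}\subset\mathbb{RP}^3$.

**The second half.** Following Kovalev and Lee [KL], let $Z_+$ be the blow-up of
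$$(S_+\times\mathbb P^1)\big/\big((p,z)\sim(cp,1/z)\big)$$
along its singular curves $C\times\{\pm1\}$. Let $V_+$ be the complement of the fibre $z\in\{0,\infty\}$. Use the product Kähler class minus a small multiple of the exceptional divisors.

The map $(p,z)\mapsto(cp,z)$ induces a holomorphic involution $\iota$ of $V_+$. It negates the holomorphic volume form, and by (i) it preserves the metric. One component of its fixed set is the proper transform of $C\times(\mathbb C^*/\mathbb Z_2)\cong C\times\mathbb C$.

**Gluing.** Write $f/g=e^{-u-i\vartheta}$, and trivialise the ends equivariantly. The limiting 3-form on the neck is
$$d\theta\wedge du\wedge d\vartheta+d\theta\wedge\omega^I+d\vartheta\wedge\omega^J+du\wedge\omega^K .$$
Consider the involutions
$$(\theta,v)\mapsto(\theta,cv)\ \text{ on }S^1\times V_-,\qquad(\vartheta,v)\mapsto(-\vartheta,\iota v)\ \text{ on }S^1\times V_+.$$
On the neck both equal $(u,\theta,\vartheta,p)\mapsto(u,\theta,-\vartheta,cp)$, which negates this form. Each holomorphic volume form is determined by its limit, so both involutions negate the product G₂-forms.

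For the cutoff in (ii), use the primitives obtained by integrating in $u$ from infinity. These are equivariant. We obtain an involution of $M$ sending $\varphi_*$ to $-\varphi_*$, so $\varphi_*$ pulls back to zero on its fixed set. The component meeting the neck in $\{\vartheta=\pi,\ p\in C\}$ is
$$(S^1\times D^3)\cup_{S^1\times S^2}(D^2\times S^2)=\partial(D^2\times D^3)\cong S^4 .$$

**Holonomy.** The manifold $V_-$ is simply connected, because $Z_-$ is and an exceptional line meets $S$ transversely in one point. The manifold $V_+$ resolves the quotient of $S_+\times\mathbb C$ by an infinite dihedral group generated by elements with fixed points, so it is also simply connected. By van Kampen's theorem, $\pi_1(M)=1$.

Hence the torsion-free structure in (ii) has holonomy G₂. It is $C^0$-close to $\varphi_*$, so the segment between them is the required path. ∎
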